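# Phase separation in the two-dimensional Hubbard model at strong coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the repulsive Hubbard model on the square lattice phase separates at low doping when $U/t$ is large. At all temperatures below a small multiple of $t^2/U$, the density is a discontinuous function of the chemical potential. The jump is asymptotic to an explicit multiple of $\sqrt{t/U}$. Consequently the free energy and the ground-state energy are exactly affine on an interval of densities. The same holds for the $t$–$J$ model at small $J/t$. This establishes the phase separation predicted by Visscher and by Emery, Kivelson and Lin.

## 1. Introduction

### 1.1 Motivation

At half filling and strong repulsion, the Hubbard model is a Heisenberg antiferromagnet. A basic question is what happens when a few electrons are removed. A hole moves most easily through aligned spins [17]. On this basis Visscher [24] and Emery, Kivelson and Lin [8] predicted the following.

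1. The holes gather in a hole-rich phase, which coexists with the antiferromagnet.
2. The density therefore jumps at one value of the chemical potential.
3. In two dimensions the jump is of order $\sqrt{J/t}$, where $J=4t^2/U$.

On the square lattice this picture has long been disputed; see [4, Section 11.2]. Numerical work on the $t$–$J$ model has been read as showing phase separation at all $J>0$ [12], and also as showing it only above a positive threshold [19, 20]. Its absence in the Hubbard model for every $U>0$ has been conjectured [19]. At $U=\infty$, separation from the undoped insulator is excluded by variational bounds [2].

The closest rigorous results in the positive direction concern one species of heavy particles. Freericks, Lieb and Ueltschi [10] proved segregation in the ground state of the Falicov–Kimball model, and Ueltschi [23] extended it to sufficiently asymmetric hopping. In those works the heavy particles define a classical domain, and the light ones pay an energy proportional to its boundary. We know of no earlier proof for the Hubbard model with equal hopping.

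We prove a density jump of the predicted size for the nearest-neighbor Hubbard and $t$–$J$ models on $\mathbb Z^2$, with no external field, at zero and at low positive temperature.

### 1.2 The Hamiltonians

We set $t=1$. The Hubbard Hamiltonian is
$$
H=-\sum_{\langle xy\rangle,\sigma}\bigl(c^\dagger_{x\sigma}c_{y\sigma}+c^\dagger_{y\sigma}c_{x\sigma}\bigr)+U\sum_x n_{x\uparrow}n_{x\downarrow}.
$$
For a bond $b=\langle xy\rangle$, let $s_b=\frac14n_xn_y-\mathbf S_x\cdot\mathbf S_y$ be the singlet projection. The $t$–$J$ Hamiltonian acts on configurations with no doubly occupied sites (*doublons*). It is the projected hopping term minus $J\sum_b s_b$. For the Hubbard model we put $J=4/U$.

Let $\mathsf e$ be the infinite-volume limit of the largest eigenvalue of $\sum_b s_b$ per site. Numerically, $\mathsf e\approx1.17$. Define
$$
\kappa=(8\pi\mathsf eJ)^{1/4},\qquad x_\star=\frac{\kappa^2}{4\pi}=\sqrt{\frac{\mathsf eJ}{2\pi}} .
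$$

### 1.3 Heuristic derivation and outline

Suppose the spins are aligned in a region $\Omega$ containing all $N$ holes. The holes are then spinless fermions, with kinetic energy about $2\pi N^2/|\Omega|$ above the band bottom. The region loses exchange energy $\mathsf eJ|\Omega|$. The sum is smallest when $N/|\Omega|=x_\star$, and its minimum is linear in $N$.

There are two difficulties. First, the direction of alignment can vary, which exposes the holes to an arbitrary magnetic field. We need a sharp lower bound on their energy that allows for this field.

Second, an asymptotically linear energy need not be exactly linear. An arbitrarily small correction could favor finite droplets of enormous size. Both phases are expected to be gapless, and we have no convergent expansion for either. We show instead that two samples of the same phase can be joined at a cost much smaller than the surface tension. A state containing large droplets can then be improved by reassembling independent copies of it.

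Section 2 states the results. Section 3 contains the proofs: the energy bound in Section 3.2, the joining of states in Section 3.3, the surface tension in Section 3.4, and the reassembly in Section 3.5.

## 2. Rigorous results

### 2.1 The model

Let $\mathbb T$ be the torus of even side $L$, and let $\mathsf N$ be the electron number. The pressure
$$
p(\mu)=\lim_{L\to\infty}\frac1{\beta L^2}\log\operatorname{Tr}e^{-\beta(H-\mu\mathsf N)}
$$
is convex. Its one-sided derivatives define the dopings $x_\pm(\mu)=1-p'(\mu\mp0)$, with $x_-\le x_+$.

Let $f_\beta(x)$ be the canonical free energy per site at electron density $1-x$. It is the Legendre transform of $p$. The ground-state energy per site is $f_\infty(x)$.

### 2.2 Main theorems

**Theorem 2.1.** *For every $\eta\in(0,\frac14)$ there are $J_0>0$ and $B_0<\infty$ with the following property. If $J=4/U\le J_0$ and $B_0/J\le\beta<\infty$, then the Hubbard model has a chemical potential $\mu_c$ such that*
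$$
|4-\mu_c-\kappa^2|\le\eta\kappa^2,\qquad |x_-(\mu_c)|\le\eta x_\star,\qquad |x_+(\mu_c)-x_\star|\le\eta x_\star .
$$
*In particular, the pressure is not differentiable at $\mu_c$.*

**Theorem 2.2.** *The same statement holds for the $t$–$J$ model with $0<J\le J_0$.*

### 2.3 Phase diagram

**Corollary 2.3.** *In both models, for $J\le J_0$ and $\beta\in[B_0/J,\infty]$, the function $f_\beta$ is affine on $[\eta x_\star,(1-\eta)x_\star]$.*

For finite $\beta$ this is Legendre duality. The case $\beta=\infty$ follows because the interval does not depend on $\beta$ and $|f_\beta-f_\infty|\le\beta^{-1}\log4$.

**Remark 2.4.** We do not show that the hole-poor phase has doping exactly zero at zero temperature, and we claim no magnetic long-range order. The constant $J_0$ is not explicit, so the theorems do not address intermediate coupling.

**Remark 2.5.** Su [21] argued from the pseudospin symmetry that the square-lattice Hubbard model has no phase separation at positive temperature, at any filling. That symmetry of $H-\mu\mathsf N$ holds only at $\mu=U/2$, whereas $\mu_c$ is close to $4$. By Theorem 2.1, continuity of the density does not extend to all $\mu$.

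## 3. Proofs

The letters $c,C$ denote positive absolute constants, with further dependence shown by subscripts. The symbol $o(1)$ refers to $\kappa\to0$, uniformly in the state and in all $L\ge L_0(\kappa)$. All states commute with fermion parity. We write $|X|^2=X^\dagger X$ and $\|X\|^2=\langle X^\dagger X\rangle$.

We use the scales
$$
\theta=(\log\kappa)^{-2},\qquad \delta=\kappa^{0.03},\qquad \ell\approx\kappa^{-0.99},\qquad m\approx A\kappa^{-1/2}.
$$
Here $\ell$ is even, and the constant $A$ is fixed in Section 3.3. Lengths of order $1/\kappa$ are rounded to multiples of $\ell$.

### 3.1 Preliminaries

Let $h_x$ and $D_x$ project onto a hole and a doublon at $x$. Change the sign of $c_{x\sigma}$ on one sublattice, so that the hopping has a plus sign. For $b=\langle xy\rangle$, let $T_b\ge0$ be $h_x+h_y$ plus the part of the hopping that exchanges a hole with a single electron. Let $T'_b$ be the part that exchanges a doublon with a single electron. We write $T(X)=\sum_{b\subset X}\langle T_b\rangle$ and $N(X)=\sum_{x\in X}\langle h_x\rangle$.

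Put $\Lambda=4-\mu$. For a weight $w:\mathbb T\to[0,1]$, let $w_b$ be its mean on $b$, and set
$$
K^0(w)=\sum_bw_b\bigl[T_b+J(\tfrac{\mathsf e}2-s_b)\bigr]-\Lambda\sum_xw_xh_x ,
$$
$$
K(w)=K^0(w)+\sum_{b=\langle xy\rangle}w_b\Bigl[\tfrac{U-\mu}4(D_x+D_y)+T'_b+r_b\Bigr].
$$
We omit $w$ when $w=1$, and we assume $\Lambda\in[\kappa^2/4,4\kappa^2]$. For the $t$–$J$ model we take $K=K^0$, which equals $H-\mu\mathsf N+(\mu+\mathsf eJ)L^2$. For the Hubbard model, $r_b$ comes from the usual strong-coupling transformation; compare [6].

**Lemma 3.1.** *A unitary commuting with $\mathsf N$ and with even translations maps $H-\mu\mathsf N+(\mu+\mathsf eJ)L^2$ to $K$. Each $r_b$ acts within a fixed distance of $b$, has operator norm at most $CJ$, and satisfies*
$$
|\langle r_b\rangle|\le o(\kappa^4)+o(\kappa^2)\sum_{x\text{ near }b}\langle h_x+D_x\rangle. \tag{3.1}
$$

*Proof.* Let $V_b^\pm$ be the hopping terms that change the doublon number by $\pm1$. Split the bonds into four matchings, and conjugate successively by the products of $\exp((V_b^+-V_b^-)/U)$ over them. This cancels $V_b^\pm$ at order one.

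Compressed to singly occupied sites, the terms of order $1/U$ vanish except for $-V_b^-V_b^+/U=-Js_b$. So $r_b$ has norm $O(J)$ and compression $O(J^2)$. If $q$ is the sum in (3.1), then $|\langle r_b\rangle|\le CJ^2+CJ\sqrt q\le CJ^{5/4}+CJ^{3/4}q$. ∎

We next work without doublons. For a permutation $\pi$ of sites, let $\tau_\pi$ be its second quantization multiplied by $\operatorname{sgn}\pi$. Then $\tau_{xy}$ exchanges two spins and equals $-1$ on two holes. On a bond with one hole, $T_b=1-\tau_{xy}$.

A *frame* is a unit vector $n$ together with a spinor $\uparrow$ pointing along it. Let $u_x$ project onto $\uparrow$ at $x$, and put $d_x=1-u_x$. A site that is not $\uparrow$ is *impure*.

The operator $a_x=c^\dagger_{x\uparrow}h_x$ fills a hole. Since $\{a_x,a_y^\dagger\}=\delta_{xy}(h_x+u_x)$, the operator norm of $\sum f_xa_x$ is at most $\|f\|_2$. Also
$$
a_xu_y-a_yu_x=a_xu_y(1-\tau_{xy}),\qquad T_{\langle xy\rangle}=|a_xu_y-a_yu_x|^2+T_{\langle xy\rangle}d_xd_y. \tag{3.2}
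$$
Let $Q_{xy}$ be one minus the projection onto the spin triplet at $x,y$. Comparing kernels gives, in every frame,
$$
Q_{xy}\le d_x+d_y,\qquad d_x\le C(d_y+Q_{xy}),\qquad Q_{yy'}\le C(Q_{xy}+Q_{xy'}). \tag{3.3}
$$

A *patch* is a $3\times3$ square $P$. Put $T_P=\sum_{b\subset P}T_b$, and let $e_P$ be the indicator that $P$ has at least two impure sites. Below, $x'$ denotes a neighbor of $x$. Sums over $P$ run over $O(|x-y|)$ patches along an L-shaped path from $x$ to $y$.

**Lemma 3.2.** *The following operator inequalities hold.*

(a) $|h_x(1-\tau_{xy})|^2\le C|x-y|\sum_PT_P$.

(b) *For $y\ne x,x'$, we have $h_xQ_{x'y}\le C|x-y|\sum_PT_P(e_P+1_{y\notin P}d_y)$. Each patch may use its own frame.*

(c) *Let $X$ be a union of squares of side $1/\kappa$, and let $f:X\to[0,1]$ have Lipschitz constant $O(\kappa)$. For every $\vartheta>0$,*
$$
\kappa^2\sum_{x\in X}f_x^2h_x\le\vartheta\sum_{b\subset X}f_b^4T_b+C_\vartheta\kappa^4|\operatorname{supp}f| .
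$$

*Proof.* Consider configurations with a hole in $P$. A vector in the kernel of $T_P$ is invariant under moves of holes, and vanishes when two holes are adjacent. So it has exactly one hole. Moves of that hole generate all even permutations of the eight spins, two of which are always equal. The vector is therefore invariant under every $\tau_\pi$; this is Nagaoka's argument [17]. By finite dimensionality, for permutations of $P$ and distinct sites of $P$,
$$
|h_x(1-\tau_\pi)|^2\le CT_P,\qquad h_xQ_{yy'}\le CT_P. \tag{3.4}
$$

(a) Write $\circ$ for the hole. Along the path, perform
$$
(\circ,\sigma_1,\dots,\sigma_k)\to(\sigma_1,\dots,\sigma_k,\circ)\to(\circ,\sigma_k,\sigma_1,\dots,\sigma_{k-1})\to(\sigma_k,\sigma_1,\dots,\sigma_{k-1},\circ).
$$
This writes the transposition as a product of $O(k)$ permutations of patches containing the hole. Telescope, and use (3.4).

(b) Move the pair $(x,x')$ towards $y$ by patch permutations, until a patch contains all three sites. One step changes $\|h_xQ_{x'y}\|$ by at most $\|h_xQ_{x'y}(1-\tau_\pi)\|$. By (3.3) and (3.4), the square of this is at most $C\langle T_P(e_P+d_y)\rangle$, since $e_P$ and $d_y$ commute with $\tau_\pi$ and $T_P$. In the last patch use the second bound in (3.4), multiplied by $e_P$.

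(c) Let $S$ be a square of side $r\ge3$, with hole number $N_S$ and kinetic energy $T_S$. We have $2h_xh_y=h_xh_y(1-\tau_{xy})$ and $\tau_{xy}=\tau_{xz}\tau_{xy}\tau_{yz}$. Telescoping gives three terms as in (a), each with a spectator hole at the third site. Summing over distinct $x,y,z\in S$ gives $r^2N_S(N_S-1)\le Cr^4N_ST_S$. Hence $N_S\le1+Cr^2T_S$.

Cover $\operatorname{supp}f$, with bounded overlap, by squares in $X$ whose side is a small multiple of $f/\kappa$, and apply this bound. Where that side is less than $3$, use $\kappa^2f^2\le C_\vartheta\kappa^4$. ∎

Define the misalignment energies
$$
\mathcal D_r(X)=r^{-4}\sum_{x\in X}\sum_{x'}\sum_{\substack{|y-x|_\infty\le r\\ y\neq x,x'}}\langle h_xQ_{x'y}\rangle,\qquad \mathcal D=\mathcal D_{10m}+\mathcal D_{10\ell}.
$$
By (b), $\mathcal D_r(X)$ is at most $C$ times the kinetic energy within distance $Cr$ of $X$. More precisely,
$$
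\mathcal D(\mathbb T)\le\sum_b\langle T_bv_b\rangle,\qquad v_{\langle st\rangle}=Cd_sd_t+\sum_{y\ne s,t}\varpi(\langle st\rangle,y)\,d_y. \tag{3.5}
$$
Here $\varpi\ge0$ has range at most $11\ell$ and bounded row and column sums. If nearby patches use different frames, $v_b$ is a sum of such expressions. In all cases $0\le v_b\le C$, and $v_b$ commutes with $T_b$.

Put $\mathcal M_x=\sum_{x'}\langle h_xd_{x'}\rangle$. Then (3.2), (3.3) and Lemma 3.2 give
$$
\|a_x-a_y\|^2\le C|x-y|\sum_P\langle T_P\rangle+C(\mathcal M_x+\mathcal M_y). \tag{3.6}
$$

We extract classical information by weak measurements. Let $p$ be a probability weight on sites, with maximum $p_*$. Put $\mathbf m=\sum_xp(x)\,2\mathbf S_x$. Fix a smooth real $g$ supported in $[-1,1]$ with $\int g^2=1$, and write $g_\varsigma(t)=\varsigma^{-1/2}g(t/\varsigma)$. The measurement with accuracy $\varsigma$ has outcome $\xi\in\mathbb R^3$ and Kraus operators
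$$
g_\varsigma(\mathbf m_3-\xi_3)\,g_\varsigma(\mathbf m_2-\xi_2)\,g_\varsigma(\mathbf m_1-\xi_1).
$$
It commutes with the hole positions.

By Fourier transformation, averaging over $\xi_i$ rotates the spin at $x$ about the $i$th axis by an angle $\vartheta_ip(x)$. Here $\vartheta_i$ is symmetric with variance $C/\varsigma^2$. So the measurement raises $\langle T_{\langle xy\rangle}\rangle$ on average by at most
$$
C\varsigma^{-2}|p(x)-p(y)|^2\langle h_x+h_y\rangle. \tag{3.7}
$$

**Lemma 3.3.** *Let $\mathbb E$ average over the outcome and the conditional state. Then*
$$
\mathbb E\langle h_x|\mathbf m-\xi|^2\rangle\le C\Bigl(\varsigma^2+\frac{p_*^2}{\varsigma^2}\Bigr)\langle h_x\rangle,\qquad
\mathbb E\sum_i\langle1_{|\mathbf m_i-\xi_i|>2\varsigma}\rangle\le \frac{Cp_*^2}{\varsigma^4}.
$$
*For any $\xi$, in the frame $n=\xi/|\xi|$,*
$$
d_{x'}+(1-n\cdot\mathbf m)\le C\Bigl(\sum_{y\ne x,x'}p(y)Q_{x'y}+|\mathbf m-\xi|^2+p_*\Bigr). \tag{3.8}
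$$

*Proof.* Just after the $i$th factor is applied, $|\mathbf m_i-\xi_i|\le\varsigma$. The later random rotations change $\mathbf m_i$ by an operator of norm at most $Cp_*\sum_j|\vartheta_j|$. The first bound follows from the triangle inequality. The second follows from the bound of [7]: for Hermitian $X,Y$, the norm of $1_{|X+Y|>2\varsigma}1_{|X|\le\varsigma}$ is at most the norm of $Y$ divided by $\varsigma$.

For $|t|\le1$ we have $1-t\le C(1-t^2+(t-|\xi|)^2)$. Hence $1-n\cdot\mathbf m\le C(1-|\mathbf m|^2+|\mathbf m-\xi|^2)$. Moreover,
$$
1-|\mathbf m|^2\le4\sum_{y\ne y'}p(y)p(y')Q_{yy'}+p_*,\qquad \sum_yp(y)d_y\le1-n\cdot\mathbf m .
$$
Now (3.3) gives (3.8). ∎

Divide $\mathbb T$ into square *cells* of side $\ell$. To *probe* a cell $B$, first replace each doublon in it by a fixed spin. Then measure with $p$ uniform on $B$ and accuracy $\delta$.

**Lemma 3.4.** *Let $w$ have Lipschitz constant $O(\kappa)$. In any state, probing a cell raises $\langle K(w)\rangle$ on average by at most $o(\kappa^4)\ell^2$. For $w=1$, one may subtract $cU$ times the expected number of doublons removed.*

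*Proof.* Removing a doublon at $x$ leaves $T_b$ unchanged and gains $\frac14(U-\mu)w_b\langle D_x\rangle$ on each bond $b\ni x$. This gain absorbs the change in $T'_b$ on interior bonds. On the $4\ell$ boundary bonds it does so up to $C/U$ each, since $|\langle T'_b\rangle|\le2\langle D_x\rangle^{1/2}$. The terms of norm $O(J)$ change by at most $CJ\sum_x(w_x+C\kappa)\langle D_x\rangle^{1/2}$, which is absorbed up to $o(J)\ell^2$.

The measurement costs $C\ell^{-4}\delta^{-2}$ on each boundary bond and $o(J)$ on each other bond. Finally, $\ell^{-5}\delta^{-2}=o(\kappa^4)$. ∎

A state is *probed* on a set of cells if it has no doublons there and comes with an outcome $\xi_B$ for each of them. Put $n_B=\xi_B/|\xi_B|$. Let $\Omega$ be the union of the cells with $|\xi_B|\ge1-\theta$. For $x\in B$, set $\nu_x=n_B$ if $B\subset\Omega$, and $\nu_x=0$ otherwise. Define
$$
\mathcal P(X)=\kappa^6\sum_{x\in X}\sum_{|y-x|\le1/\kappa}|\nu_x-\nu_y|^2,\qquad
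\mathcal Z(X)=\kappa^{-1}\sum_{B\subset X}\sum_i\langle1_{|\mathbf m_{B,i}-\xi_{B,i}|>2\delta}\rangle .
$$
Thus $\mathcal P$ measures the perimeter of $\Omega$ and the variation of the spin direction. The quantity $\mathcal Z$ measures inaccurate outcomes. By Lemma 3.3, probing gives
$$
\mathbb E\,\mathcal Z(B)=o(\kappa^4)\ell^2 . \tag{3.9}
$$
We collect error terms in $\mathcal R=T+\kappa^2N+\mathcal Z$. In estimates for a single cell or a pair of cells, $\mathcal R$ is evaluated within distance $C\ell$ of them.

### 3.2 A lower bound on the energy

**Proposition 3.5.** *Every state probed on all of $\mathbb T$ satisfies*
$$
\langle K^0\rangle\ge\frac{\kappa^4-\Lambda^2}{8\pi}|\Omega|+c(\mathcal P+\mathcal D)(\mathbb T)-o(1)\bigl(\kappa^4L^2+\mathcal Z(\mathbb T)\bigr).
$$
*The constant $c$ does not depend on $A$.*

We first reduce the kinetic energy to a one-body form without losing the sharp constant. The next lemma allows a row to contain impure sites. Its proof uses chaining as in [11].

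**Lemma 3.6.** *Let $f$ be a function on a row of $2\ell$ sites that vanishes at the $k$ impure sites. Put $t(s)=\min(s,2\ell-s)/\ell$, and let $\mathcal E=\sum|f(s)-f(s')|^2/|s-s'|^3$, summed over distinct pure sites. Then*
$$
\Bigl|\sum_{s:\ s\text{ or }s+1\text{ impure}}t(s)\bigl(f(s)-f(s+1)\bigr)\Bigr|^2\le Ck\bigl(\mathcal E+\ell^{-2}\|f\|_2^2\bigr).
$$

*Proof.* The sum is the sum over all bonds minus the sum over pure bonds. Call a site *sound* if every interval containing it is at least half pure. By the covering lemma, at most $4k$ sites are unsound. If no site is sound, then $k\ge\ell/2$. In that case bound the two sums separately, the first after summation by parts.

Otherwise, compare the means of $f$ over the pure sites in intervals of dyadic lengths starting at a sound site. The differences sum geometrically. For sound $s<s'$ this gives
$$
|f(s)-f(s')|^2\le C(s'-s)\,\mathcal E([s,s']),\qquad |f(s)|^2\le C(\ell\mathcal E+\|f\|_2^2/\ell).
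$$
Let $\tilde f$ be a piecewise constant extension of $f$ from the sound sites. Replacing $f$ by $\tilde f$ in the sum over all bonds changes it by at most
$$
\ell^{-1}\sum_{s\text{ unsound}}\bigl(|f(s)|+|\tilde f(s)|\bigr)\le C\sqrt k\,\bigl(\sqrt{\mathcal E}+\|f\|_2/\ell\bigr).
$$
The bonds with two sound ends now cancel. What remains are jumps across gaps of total length $O(k)$, and $O(k)$ pure bonds. By Cauchy–Schwarz, both contribute $O(\sqrt{k\mathcal E})$. ∎

A *link* $\lambda=(B,B')$ is a pair of adjacent cells. It is *good* if every cell $B''$ within distance $20\ell$ lies in $\Omega$ and has $|n_{B''}-n_B|^2\le\theta$. Let $t_\lambda(b)$ be the weight of Lemma 3.6 on the bonds of $B\cup B'$ parallel to $\lambda$. Then $\sum_\lambda t_\lambda(b)=1$.

Choose a spinor $\zeta_B$ along $n_B$. For $B\subset\Omega$ put $\Phi_B=\ell^{-1}\sum_{x\in B}a_x$ in this frame, and otherwise put $\Phi_B=0$. On a good link, let $e^{-i\phi_\lambda}$ be the phase of $\langle\zeta_B,\zeta_{B'}\rangle$, and define
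$$
q_\lambda(\Phi)=\|\Phi_B-e^{i\phi_\lambda}\Phi_{B'}\|^2,\qquad q'_\lambda(\Phi)=\|\Phi_B\otimes\bar\zeta_B-\Phi_{B'}\otimes\bar\zeta_{B'}\|^2 .
$$
On the other links, put $q_\lambda=q'_\lambda=\theta^{3/2}(\|\Phi_B\|^2+\|\Phi_{B'}\|^2)$. In (3.5), give each patch the frame of the cell containing its center.

**Lemma 3.7.** *On a good link,*
$$
\ell^{-2}q_\lambda\le\sum_bt_\lambda(b)\langle T_b(1-cv_b)\rangle+o(1)\mathcal R,\qquad
\ell^{-2}(q'_\lambda-q_\lambda)\le C\mathcal D(B\cup B')+o(1)\mathcal R .
$$
*On any other link, $N(B\cup B')\le C\theta^{-1}\ell^2\mathcal R$, and hence $\ell^{-2}q_\lambda=o(1)\mathcal R$. For every cell, $\kappa^2(N(B)-\|\Phi_B\|^2)=o(1)\mathcal R$.*

*Proof.* Put $G=B\cup B'$, with hole number $N_G$. For nearby $B''$, the definition of $\mathcal Z$ gives
$$
\langle N_G|\mathbf m_{B''}-\xi_{B''}|^2\rangle\le C\delta^2N(G)+C\kappa\ell^2\mathcal Z=o(\theta^2)\ell^2\mathcal R. \tag{3.10}
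$$
By (3.8), in the frame of $B''$,
$$
\sum_{x\in G}\mathcal M_x+\langle N_G(1-n_{B''}\cdot\mathbf m_{B''})\rangle\le C\ell^2\mathcal R. \tag{3.11}
$$
For $B''\in\{B,B'\}$, the right side can be replaced by $C\ell^2\mathcal D(G)+o(1)\ell^2\mathcal R$.

The sum of the operators $d_{x'}$ in two frames $n,n'$ is at least $c|n-n'|^2$. Since $q'_\lambda-q_\lambda\le C|n_B-n_{B'}|^2N(G)$, this proves the bound on $q'_\lambda-q_\lambda$. It also bounds $N(G)$ when two nearby directions differ. If instead $|\xi_{B''}|<1-\theta$, use
$$
\theta/2\le(1-n_{B''}\cdot\mathbf m_{B''})+|\mathbf m_{B''}-\xi_{B''}|^2/(2\theta).
$$
The last assertion of the lemma follows from the bound on $N(G)$ when $B\not\subset\Omega$, and from (3.6) and (3.11) when $B\subset\Omega$.

It remains to bound $q_\lambda$ on a good link. Work in the frame of $B$, and let $k$ count the impure sites within distance $12\ell$ of $G$. By (3.3) and (3.11),
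$$
\ell^{-2}\langle N_G\,k\rangle\le C\ell^2\mathcal R. \tag{3.12}
$$
We may compute $\Phi_{B'}$ in the frame of $B$ as well. Indeed, expand $\zeta_{B'}$ along $\zeta_B$ and its orthogonal spinor. By Cauchy–Schwarz, the orthogonal amplitude has squared norm at most $\ell^{-2}\langle N_Gk\rangle$. So the squared error is $O(\theta)\ell^2\mathcal R$. Changing all frames in $v_b$ to that of $B$ changes it by $O(\sqrt\theta)$.

Purify the state to a vector $\psi$. For a configuration $\sigma$, put $\psi_\sigma(x)=\langle\sigma|a_x|\psi\rangle$. This vanishes unless $\sigma_x=\uparrow$. The $\sigma$-component of $(\Phi_B-\Phi_{B'})\psi$ is $\sum_bt_\lambda(b)\nabla_b\psi_\sigma$.

The configurations with $k>C\theta\ell^2$ contribute at most $2\langle N_G1_{k>C\theta\ell^2}\rangle$. We have $k\le\ell^2\sum_{B''}(1-n_B\cdot\mathbf m_{B''})$ and $1-n_B\cdot\xi_{B''}\le2\theta$. So Chebyshev's inequality and (3.10) bound this contribution by $o(1)\ell^2\mathcal R$.

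For each remaining $\sigma$, subtract from $\psi_\sigma$, on the pure sites of $G$, its mean $\bar\psi_\sigma$ over those sites. The mean contributes at most $k|\bar\psi_\sigma|/\ell$. By (3.12), the squares of these contributions sum to $O(\theta)\ell^2\mathcal R$.

Apply Lemma 3.6 to the rest, row by row. By (3.2) and Lemma 3.2(a), the quantities $\mathcal E$ sum over rows and configurations to at most $C(\log\ell)\mathcal R$. The quantities $\ell^{-2}\|f\|_2^2$ sum to at most $C\mathcal R$. Hence the impure bonds contribute a vector of squared norm $O(\theta\log\ell)\ell^2\mathcal R=o(1)\ell^2\mathcal R$.

On the pure bonds, $\sum_bv_b\le Ck$. Choose $c$ with $cv_b\le\frac12$. Weighted Cauchy–Schwarz gives
$$
\Bigl|\sum_{b\text{ pure}}t_\lambda(b)\nabla_b\psi_\sigma\Bigr|^2\le(1+C\theta)\ell^2\sum_{b\text{ pure}}t_\lambda(b)(1-cv_b)|\nabla_b\psi_\sigma|^2 .
$$
Sum over $\sigma$ and use (3.2). ∎

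The form $\sum q_\lambda$ contains an uncontrolled magnetic field, so we need a magnetic version of the Berezin–Li–Yau inequality [3, 14]. The classical sharp results cover constant fields [9] or higher Riesz means [13]. The following matrix inequality supplies what is needed.

**Lemma 3.8.** *For Hermitian $n\times n$ matrices $X_1,X_2$ and $E>0$,*
$$
\int_{\mathbb R^2}\operatorname{Tr}\bigl(E-(X_1-k_1)^2-(X_2-k_2)^2\bigr)_+\,dk\le\frac{n\pi E^2}2 .
$$

*Proof.* Put $z=k_1+ik_2$, $G=X_1+iX_2-z$, $V=G^\dagger G$ and $V'=GG^\dagger$. The matrix in the integrand is $E-(V+V')/2$. Let $(v_i,e_i)$ and $(v'_j,e'_j)$ be the eigenvalues and eigenvectors of $V$ and $V'$, and put $O_{ij}=\langle e_i,e'_j\rangle$. For $F\in C^2$ and $\varphi(v)=vF'(v)$, we claim that
$$
\partial_z\partial_{\bar z}\operatorname{Tr}F(V)=\sum_{i,j}\frac{\varphi(v_i)-\varphi(v'_j)}{v_i-v'_j}\,|O_{ij}|^2 . \tag{3.13}
$$
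For $F(v)=\log(v+t)$, both sides equal $t\operatorname{Tr}(V+t)^{-1}(V'+t)^{-1}$. Expansion in $1/t$ gives the claim for polynomials, and $C^2$ approximation gives it in general.

Choose $\varphi(v)=\int_0^v(E-t)_+dt$. Then $F(v)=\frac12E^2\log v+\text{const}$ for $v\ge E$. By Green's formula, the left side of (3.13) integrates to $n\pi E^2/2$.

It remains to bound $\operatorname{Tr}\gamma(E-(V+V')/2)$, for a projection $\gamma$, by the right side of (3.13). We use the harmonic-mean form of the Nussbaum–Szkoła argument [5, 18]. Put $\alpha_i=E-v_i$, $\beta_j=E-v'_j$ and $g_{ij}=\langle e_i,\gamma e'_j\rangle$. Twice the trace equals
$$
\sum_{i,j}\Bigl[(\alpha_i^++\beta_j^+)\bigl(|O_{ij}|^2-|O_{ij}-g_{ij}|^2\bigr)-(\alpha_i^-+\beta_j^-)|g_{ij}|^2\Bigr].
$$
Maximizing a summand over $g_{ij}$ gives $\bigl((\alpha_i^+)^2-(\beta_j^+)^2\bigr)|O_{ij}|^2/(\alpha_i-\beta_j)$. This is twice the summand in (3.13). ∎

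*Proof of Proposition 3.5.* Regard cells as lattice points, and let $n=|\Omega|/\ell^2$ and $E=\Lambda\ell^2$. The matrix $\gamma_{BB'}=\langle\Phi_{B'}^\dagger\Phi_B\rangle$ satisfies $0\le\gamma\le1_\Omega$. Let $\mathcal H$ and $\mathcal H'$ be the operators on the cells of $\Omega$ with forms $\sum q_\lambda$ and $\sum q'_\lambda$. By Lemma 3.7 and (3.5), for a small absolute $c'>0$,
$$
T-\Lambda N\ge\ell^{-2}\bigl[(1-c')\operatorname{Tr}\gamma(\mathcal H-E)+c'\operatorname{Tr}\gamma(\mathcal H'-E)\bigr]+c\mathcal D-o(1)\mathcal R. \tag{3.14}
$$
Deleting two cycles of cells costs $O(L)$, so we may regard $\Omega$ as planar.

Assign arbitrary phases to the links that are not good. Along a straight segment of $r\ge\theta^{-2}$ links, with total phase $\phi$,
$$
|\psi_B-e^{i\phi}\psi_{B+re}|^2\le(r+C\theta^{-3/2})\sum_\lambda q_\lambda(\psi)=(1+o(1))\,r\sum_\lambda q_\lambda(\psi). \tag{3.15}
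$$
If all links are good, this is Cauchy–Schwarz. Otherwise, bound each endpoint by walking to the nearest link that is not good. The same inequality holds for $q'$, with $\psi_B\bar\zeta_B$ in place of $\psi_B$ and no phase.

*The operator $\mathcal H$.* We show that
$$
\operatorname{Tr}(E-\mathcal H)_+\le(1+o(1))\,nE^2/(8\pi). \tag{3.16}
$$
Let $\gamma_0=1_{\mathcal H<E}$, and let $\mathsf U_1,\mathsf U_2$ be the magnetic shifts. Put $r_0=\lceil\theta^{-2}\rceil$, and let $r$ range over $2^jr_0$ with $1\le j\le\log(1/\theta)$.

Fix $\vartheta>0$. For $|k|\le\pi-\vartheta$, set $f_k(e^{is})=\operatorname{Arg}e^{i(s+k)}-k$. This equals $s$ when $|s|<\vartheta$, and is always at most $2\pi$ in modulus. Summing a geometric series gives
$$
\operatorname{avg}_j4^{-j}f_k(e^{i2^js})^2\le(1+C\vartheta+o(1))|1-e^{is}|^2 .
$$
Together with (3.15), this yields, on functions supported in $\Omega$,
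$$
\operatorname{avg}_r\,r^{-2}\sum_{i=1,2}f_{k_i}(\mathsf U_i^r)^2\le(1+C\vartheta+o(1))\mathcal H . \tag{3.17}
$$

For $\psi$ in the range of $\gamma_0$, the Dirichlet energy of $|\psi|$ is at most $\theta^{-3/2}E\|\psi\|_2^2$. Here $E$ is a positive power of $\kappa$, while $r$ is polylogarithmic. So every coset $\mathcal L$ of $r\mathbb Z^2$ satisfies $r\|1_{\mathcal L}\psi\|_2\le(1+o(1))\|\psi\|_2$. Equivalently,
$$
r^21_{\mathcal L}\gamma_01_{\mathcal L}\le(1+o(1))1_{\Omega\cap\mathcal L}.
$$
Conjugation by a plane wave turns both operators $f_{k_i}(\mathsf U_i^r)$ into $\operatorname{Arg}\mathsf U_i^r-k_i$. Let $X_i$ be the compression of $\operatorname{Arg}\mathsf U_i^r$ to $\Omega\cap\mathcal L$. The square of a compression is at most the compression of the square.

Now average over $k$, apply Lemma 3.8 at energy $r^2E'$, and sum over $\mathcal L$. For every $E'>0$ this gives
$$
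\operatorname{avg}_k\operatorname{Tr}\gamma_0\Bigl(E'-r^{-2}\sum_if_{k_i}(\mathsf U_i^r)^2\Bigr)\le(1+o(1))\frac{n\pi E'^2}{2(2\pi-2\vartheta)^2}.
$$
Take $E'=(1+C\vartheta+o(1))E$, use (3.17), and let $\vartheta\to0$. This proves (3.16).

*The operator $\mathcal H'$.* As in [10], the remainder in Berezin's bound controls the boundary. Embed $\gamma$ in two-component functions by $\psi\mapsto\psi\bar\zeta$, and call the result $\Gamma$. Then $0\le\Gamma\le\Pi$, where $\Pi_B=1_{B\subset\Omega}\,\bar\zeta_B\bar\zeta_B^\dagger$.

Average the $q'$-version of (3.15) over $r\in[r_0,2r_0]$. It shows that $\mathcal H'$ dominates the Fourier multiplier $(1-o(1))\min(|k|^2,2E)$. Put $\mathsf h(k)=\min(|k|^2,2E)-E$, with positive and negative parts $\mathsf h_\pm$. Then
$$
\begin{aligned}
\operatorname{Tr}\Gamma\mathsf h+\frac{nE^2}{8\pi}&=\operatorname{Tr}\mathsf h_+\Gamma+\operatorname{Tr}\mathsf h_-(\Pi-\Gamma)\ \ge\ \operatorname{Tr}\mathsf h_+\Gamma^2+\operatorname{Tr}\mathsf h_-(\Pi-\Gamma)^2\\
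&\ge c\iint\min\bigl(\mathsf h_+(k+q),\mathsf h_-(k)\bigr)\,|\hat\Pi(q)|^2\,dk\,dq\ \ge\ cE\int\min(|q|^2,E)\,|\hat\Pi(q)|^2dq .
\end{aligned}
$$
Here $|\hat\Pi|$ is the Hilbert–Schmidt norm. Since $|\Pi_B-\Pi_{B'}|\ge c|\nu_B-\nu_{B'}|$, the last expression is at least $c\ell^2\mathcal P$.

*The exchange energy.* In any cell, $\sum_{b\subset B}s_b\le(\mathsf e+o(1))\ell^2$. In a cell of $\Omega$,
$$
\sum_{b\subset B}\langle s_b\rangle\le4\ell^2\langle1-n_B\cdot\mathbf m_B\rangle\le C\ell^2(\theta+\delta+\kappa\mathcal Z(B)). \tag{3.18}
$$
So the exchange terms contribute at least $\mathsf eJ|\Omega|=\kappa^4|\Omega|/(8\pi)$, up to the allowed error. Finally, Lemma 3.2(c) gives $\mathcal R\le C\langle K^0\rangle+C\kappa^4L^2+\mathcal Z$, which absorbs the error in (3.14). ∎

### 3.3 Joining states

From now on, macroscopic lengths are measured in units of $1/\kappa$. Fix a small $\varepsilon$, and put $W=\varepsilon^{-4}$ and $M=\varepsilon^{-9}$. Divide the torus into square *tiles* of side $M$.

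Choose a smooth $\chi_1$ that decreases from $1$ to $0$ on $[-W,W]$, with $j$th derivative $O(W^{-j})$. We require $\chi_1^2+\chi_2^2=1$, where $\chi_2(t)=\chi_1(-t)$. Products of the profiles $\chi_i^2$ give a partition of unity indexed by the tiles. For a union of tiles $V$, let $w_V$ be the corresponding weight.

The *collar* $\mathcal C$ of a tile edge is its $5W$-neighborhood. The edge is *regular* for a probed state if
$$
T(\mathcal C)\le\varepsilon^{-3}WM\kappa^2,\qquad(\mathcal P+\mathcal D+\mathcal Z)(\mathcal C)\le d_*\kappa^2 .
$$
Its *type* is FM if $\Omega$ covers more than half of $\mathcal C$, and AF otherwise.

Suppose the torus is partitioned into unions of tiles $V_i$. For each $i$, let $\rho_i$ be a state probed within distance $40W$ of $\partial V_i$. A *seam edge* is a tile edge between two different sets. It is *matched* if it is regular, and of the same type, for both states.

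**Proposition 3.9.** *There are $A=A(\varepsilon)$ and $d_*=d_*(\varepsilon)>0$ such that, for small $\kappa$, some state $\rho$ satisfies*
$$
\langle K\rangle_\rho\le\sum_i\langle K(w_{V_i})\rangle_{\rho_i}+CM\kappa^2\bigl(\varepsilon\,\#\{\text{seam edges}\}+\#\{\text{unmatched seam edges}\}\bigr).
$$
*On the sites farther than $30W$ from the seams, $\rho$ is the product of the restrictions of the $\rho_i$ to the $V_i$. No doublons are created. The same statement holds for $K^0$.*

*Proof.* Call a quantity *small* if it tends to zero, uniformly, when first $\kappa\to0$, then $d_*\to0$, and then $A\to\infty$ and $\alpha\to0$. Here $\alpha$ is an auxiliary parameter and $\varepsilon$ is fixed.

We use the on-site channel with Kraus operators $1-h_x+\chi_xh_x$ and $(1-\chi_x^2)^{1/2}a_x$. It *damps* the holes: it multiplies $\langle h_x\rangle$ by $\chi_x^2$ and replaces $T_b$ by
$$
\chi_x\chi_yT_b+(\chi_x-\chi_y)(\chi_xh_x-\chi_yh_y). \tag{3.19}
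$$

A *post* is the square of half-side $20W$ around an endpoint of a seam edge. Choose a smooth weight $\omega$ that equals $1$ outside the posts and $0$ on the concentric squares of half-side $12W$. Within each collar, let it depend only on the coordinate along the edge. We first assemble a state and estimate its energy with weight $\omega$. On the concentric squares of half-side $11W$ we put fixed spins, so different edges are handled on disjoint sets.

*Step 1: regular edges.* All sums in this step are over the $4W$-neighborhood of a regular edge. Lemma 3.2(c) gives $N\le C\varepsilon^{-3}WM$. The function $\langle h_x\rangle^{1/2}$ has Dirichlet energy at most $T$, so Ladyzhenskaya's inequality gives $\sum\langle h_x\rangle^2\le C_\varepsilon\kappa^2$.

By the Poincaré inequality for $\mathcal P$, the sum $\kappa^2\sum|\nu_x-\bar\nu|^2$ is small for some constant $\bar\nu$. We can take $\bar\nu=0$ for type AF and $|\bar\nu|=1$ for type FM. It follows that $\sum|\nu_x-\bar\nu|^2\langle h_x\rangle$ is small.

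For type AF, this and Lemma 3.7 show that $N$ is small.

For type FM, use the frame $\bar\nu$. By (3.11) and (3.18), $\sum\mathcal M_x$ and $\kappa^2\sum\langle s_b\rangle$ are small. Let $\Psi_B$ be the $\uparrow$-component of $\Phi_B\otimes\bar\zeta_B$. By (3.6), $\sum_B\sum_{x\in B}\|a_x-\ell^{-1}\Psi_B\|^2$ is small. These quantities remain small after multiplication by any function of $\alpha$.

Put $r=\alpha/\kappa$. Apply the $q'$-version of (3.15) to segments of $r/\ell$ links, and use Lemma 3.7. For a rectangle $X$, a coordinate vector $e$, and $w=\omega\chi_1^2$, we get
$$
\sum_{x\in X}w_x\,r^{-2}\|a_x-a_{x+re}\|^2\le\sum_{b\parallel e,\ \operatorname{dist}(b,X)\le2r}w_b\langle T_b\rangle+\text{small}\cdot\kappa^2 . \tag{3.20}
$$

*Step 2: alignment.* Consider a matched edge of type FM. Take it vertical, with $\rho_1$ on its left and $\rho_2$ on its right. Let $Z$ be the rectangle between two vertical lines, one on each side of the edge, chosen uniformly at distances in $[2W,2W+1]$. It stops at distance $10W$ from the endpoints of the edge. We describe the treatment of $\rho_1$; that of $\rho_2$ is symmetric.

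Cover a fixed neighborhood of all possible $Z$ by squares of side $m$. In each square, measure with accuracy $1/m$ and a smooth weight $p$ supported there, with $p\le Cm^{-2}$ and $|\nabla p|\le Cm^{-3}$. By (3.7), this costs $Cm^{-4}N=CA^{-4}\kappa^2N$ in kinetic energy. It changes $\mathcal D_{10m}$ by at most the same order.

Let $n_j$ be the measured directions. By Lemma 3.3, the expected sum of $\langle h_xd_{x'}\rangle$, in the frames of the squares near $x$, is at most
$$
Y:=C\bigl(m^2\mathcal D+m^{-2}N\bigr)\le C\kappa\,(A^2d_*+A^{-2}N).
$$
Thus $Y/\kappa$ is small. The expected hole-weighted sum of $|n_j-n_{j'}|^2$ over neighboring squares is also at most $CY$. That of $|n_j-\bar\nu|^2$ tends to zero with $\kappa$ and $d_*$.

Choose a Lipschitz map from the sphere to rotation vectors that vanishes at $\bar\nu$ and rotates each $n$ with $n\cdot\bar\nu\ge0$ to $\bar\nu$. Choose also a Lipschitz function into $[0,1]$ that equals $1$ at $\bar\nu$ and $0$ where $n\cdot\bar\nu\le0$. Evaluate both at the $n_j$ and interpolate bilinearly. Over a distance $1$ outside $Z$, let them return smoothly to $0$ and $1$. Rotate the spins by the first field, and damp the holes by the second.

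The hole-weighted squared gradients of both fields are at most $CY/m^2$, plus a small multiple of $\kappa^2$. By Cauchy–Schwarz and (3.19), the kinetic energy with any weights in $[0,1]$ increases by a small multiple of $\kappa^2$.

The rotations and the damping change the amplitudes $a_x$ by a quantity whose summed squared norm tends to zero with $\kappa$ and $d_*$. So (3.20) holds with the new state on the left and the old state on the right. Near $Z$, the new state satisfies
$$
\sum_x\mathcal M_x\le CY=\text{small}\cdot\kappa . \tag{3.21}
$$
Indeed, if all nearby $n_j$ satisfy $n_j\cdot\bar\nu\ge0$, the rotation aligns them up to $C\max|n_j-n_{j'}|$. Otherwise the damping factor is at most $C\max|n_j-n_{j'}|$.

*Step 3: transfer of the holes.* Take a partition of unity $\{\varphi\}$ on $Z$ as follows. At distance $s\le Cr$ from the left side, its members are products of one-dimensional hat functions of width comparable to $\min(1+s,r)$. Farther away they are the bilinear hats of mesh $r$. Define
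$$
S_1(x,y)=\sum_\varphi\frac{\varphi(x)\varphi(y)}{\sum_{z\in Z}\varphi(z)} .
$$
This matrix is symmetric and stochastic, hence a contraction. Define $S_2$ in the same way from the right side.

Suppose first that both states have the same frame. In each state, fill every hole in $Z$ with $\uparrow$, and record it coherently in an auxiliary fermion mode at that site. On the range of this isometry, the auxiliary annihilation operator acts as $a_x$. The row operator $(\chi_1S_1,\chi_2S_2)$ is a contraction. Adding empty modes, we therefore obtain canonical fermions
$$
\tilde a=\chi_1S_1a^{(1)}+\chi_2S_2a^{(2)}+(\text{empty modes}).
$$
Discard the old sites of $Z$. Replace them by fully polarized sites whose holes are the fermions $\tilde a$. Keep the first state to the left of $Z$ and the second to the right.

Inside $Z$ the kinetic energy of a bond is $\|\tilde a_x-\tilde a_y\|^2$. By parity, the two states contribute additively. Summation by parts, as in (3.19), turns the factor $\chi_1$ into the weight $\chi_1^2$ at a cost $CW^{-2}\kappa^2N\le C\varepsilon M\kappa^2$.

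At distance more than $Cr$ from the left side, $\nabla S_1a$ is an average of the differences $(a_x-a_{x+re})/r$. By convexity and (3.20), its weighted energy is at most the original weighted kinetic energy in $Z$, plus a small multiple of $\kappa^2$.

Within distance $Cr$ of the left side, use (3.6). The layer at dyadic distance $s$ costs at most $C\sum(\langle T_b\rangle+s^{-2}\mathcal M_x)$, summed over a strip of width $Cs$. Average over the position of the side, and sum over $s$. The total is at most $C(\alpha T+\kappa\sum\mathcal M_x)$, which is a small multiple of $\kappa^2$ by (3.21).

Consider a bond from a retained site $x$ to $y\in Z$. Since $d_xa_x=0$, (3.2) gives $\langle T_b\rangle\le3\|a_x-\tilde a_y\|^2$. These bonds obey the same estimate as the first layer.

By (3.6), $\sum\|(S_1a)_x-a_x\|^2$ is small, so the terms $-\Lambda h_x$ agree up to a small multiple of $\kappa^2$. The new exchange energy is at most $\mathsf eJ/2$ per bond, and by Step 1 the old one was nearly that. The terms $r_b$ are $o(\kappa^2)$ in total, by (3.1).

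If the two frames differ, rotate the new spins about a fixed axis perpendicular to both, passing from one frame to the other over a distance $W$. This multiplies the hopping by cosines of angles $O(\kappa/W)$, and costs another $C\varepsilon M\kappa^2$.

*Step 4: the other edges and the posts.* At every other seam edge, choose a random *cut line* parallel to it. A site at transverse coordinate $t$ should lie on the side of $\rho_1$ with probability $\chi_1(t)^2$. Use each state on its own side.

Omit the kinetic energy of the bonds crossing cut lines. The expected $\omega$-weighted energy of the assembled state is then at most $\sum_i\langle K(\omega w_{V_i})\rangle_{\rho_i}$, plus $C\varepsilon M\kappa^2$ per seam edge. Here the terms of norm $O(J)$ that straddle a junction contribute only $o(\kappa^2)$.

Finally, damp the holes with $\chi=1-f^4$. The function $f$ is smooth, equals $1$ on the posts and along the cut lines, and vanishes at distance $1$ from them. By (3.19), the omitted bonds and the posts now carry no hole energy. Elsewhere the hole energy increases by at most
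$$
-\sum_bf_b^4\langle T_b\rangle+C\kappa^2\sum_{x\text{ near }\operatorname{supp}f}(f_x^2+\kappa^2)\langle h_x\rangle .
$$
Apply Lemma 3.2(c) in the pieces left by the posts and the cut lines. The increase is at most $C\kappa^2$ per unit area of $\operatorname{supp}f$, and so is the change in the terms of norm $O(J)$. An unmatched edge therefore costs $CM\kappa^2$.

On a matched edge of type AF, $N$ is small. There the increase is at most $C\kappa^2N+CJ\sum\langle h_x\rangle^{1/2}$, a small multiple of $\kappa^2$.

Inside a post we have dropped the energy of the assembled state with weight $\omega$, and the energies of the $\rho_i$ with weights $(1-\omega)w_{V_i}$. These weights have Lipschitz square roots. By Lemma 3.2(c), each dropped energy is at least $-CW^2\kappa^2=-C\varepsilon M\kappa^2$. This completes the proof. ∎

### 3.4 Surface tension

Let $R$ be a large multiple of $M$, and call the points of $R\mathbb Z^2$ *nodes*. Let $S_j$ be the square of side $R$ centered at the node $j$. Shift all these squares, with their tiles, by a vector $\mathbf v$ chosen uniformly among the cell translations in $S_0$. Put
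$$
K_j=\mathbb E_{\mathbf v}\langle K(w_{S_j+\mathbf v})\rangle ,
$$
so that $\sum_jK_j=\langle K\rangle$. Define $K_j^0$ in the same way.

Suppose the state is probed within distance $3R$ of $j$. Consider the square of half-side $3R/4$ around $j$. Label $j$ by FM if the part of this square outside $\Omega$ has area at most $\varepsilon R^2$. Label it AF if the part inside $\Omega$ has area at most $\varepsilon R^2$. Otherwise call $j$ *mixed*. These squares overlap, so FM and AF nodes are never adjacent, even diagonally.

Let $Y_j$ be the square of half-side $(1-\varepsilon)R$ around $j$. A given site lies in the collar of an edge of $\partial(S_j+\mathbf v)$ with probability $O(W/R)$. By Markov's inequality, $M\kappa^2$ times the expected number of irregular edges on this boundary is at most
$$
I_j=C\varepsilon R\kappa^2+\frac CR\Bigl[\varepsilon^3T(Y_j)+\frac{WM}{d_*}(\mathcal P+\mathcal D+\mathcal Z)(Y_j)\Bigr].
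$$
The first term accounts for collars not contained in $Y_j$. Write $\mathcal Z_j$ for $\mathcal Z$ on the $3R$-neighborhood of $j$.

**Lemma 3.10.** *Fix $C_1$. If $R$ is large, depending on $\varepsilon$ and $C_1$, then for small $\kappa$,*
$$
K_j-C_1I_j\ge\bigl(c\sqrt\varepsilon\,1_{j\text{ mixed}}-C(1+C_1)\varepsilon\bigr)R\kappa^2-\mathcal Z_j .
$$

*Proof.* Let $\Delta_j$ be the $\mathbf v$-average of $\mathcal P+\mathcal D$ on the sites of $S_j+\mathbf v$ farther than $40W$ from its boundary.

Tile a large auxiliary torus by independent mirror images of the state on $S_j+\mathbf v$. Every regular seam edge is then matched. Join the images by Proposition 3.9, probe the altered cells again, and apply Proposition 3.5. We use this lemma only when $\Lambda=(1+o(1))\kappa^2$, which we assume here. Averaging over $\mathbf v$ gives
$$
K_j^0+CI_j\ge c\Delta_j-o(1)(\kappa^2+\mathcal Z_j). \tag{3.22}
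$$

The weight defining $K_j$ is at least $c\varepsilon^2$ on $Y_j$. So Lemma 3.2(c) gives $T(Y_j)\le C\varepsilon^{-2}(K_j^0+CR^2\kappa^2)$. With (3.1), we obtain
$$
I_j\le C\varepsilon R\kappa^2+\frac{C_\varepsilon}R\bigl((K_j^0)_++\Delta_j+\mathcal Z_j\bigr),\qquad |K_j-K_j^0|\le o(1)\bigl(\kappa^2+(K_j^0)_+\bigr).
$$
For large $R$, these bounds and (3.22) give
$$
K_j-C_1I_j\ge c\Delta_j-C(1+C_1)\varepsilon R\kappa^2-\mathcal Z_j .
$$

If $j$ is mixed, divide the square defining its label into squares of side $1/3$. Color each according to whether most of it lies in $\Omega$. Both the wrongly colored area and the length of the color boundary are at most $C\mathcal P/\kappa^2$. The isoperimetric inequality in a square gives $\mathcal P\ge c\sqrt\varepsilon R\kappa^2$ there. Hence $\Delta_j\ge c\sqrt\varepsilon R\kappa^2$. ∎

### 3.5 Proofs of Theorems 2.1 and 2.2

Both models are treated together. In this section $o(1)$ refers to $J\to0$ and $\beta J\to\infty$.

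*The leading order.* Probe all cells of the Gibbs state of $K$. Its entropy contributes $o(\kappa^4)$ per site to the free energy. By Lemmas 3.1 and 3.4, Proposition 3.5 and (3.9), the free energy per site is at least
$$
\min\{0,(\kappa^4-\Lambda^2)/(8\pi)\}+o(\kappa^4),\qquad\Lambda\in[\kappa^2/2,2\kappa^2]. \tag{3.23}
$$
The Heisenberg ground state and the polarized Fermi sea give the matching upper bound.

The free energy is concave in $\Lambda$, and minus its derivative is the doping. So the doping is $o(x_\star)$ at $\Lambda=(1-\eta/2)\kappa^2$, and $(1+\eta/2+o(1))x_\star$ at $\Lambda=(1+\eta/2)\kappa^2$. The doping is monotone, and points of differentiability are dense. It therefore suffices to rule out a sequence of parameters at which $p$ is differentiable and the doping $x$ lies in $[\eta x_\star,(1-\eta)x_\star]$.

Assume such a sequence exists. By (3.23), $\Lambda=(1+o(1))\kappa^2$. Subtract a constant of size $o(\kappa^4)$ per site from $K$, so that the Gibbs state has free energy zero. With $\mathsf S$ denoting entropy,
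$$
\langle K\rangle_\rho-\beta^{-1}\mathsf S(\rho)\ge0\quad\text{for every state }\rho . \tag{3.24}
$$
For the fully probed Gibbs state, Proposition 3.5 and Lemma 3.2(c) give
$$
\mathbb E(\mathcal P+\mathcal D+\mathcal Z)=o(\kappa^4)L^2,\qquad\mathbb E\,T\le C\kappa^4L^2 .
$$
Hence a given node is mixed with probability $o(1)$, and $\mathbb EI_j\le C\varepsilon R\kappa^2$.

Apply Proposition 3.5 to each conditional state with $\Lambda\pm s\kappa^2$ in place of $\Lambda$, and let $s\to0$ slowly. This gives $\mathbb E\bigl|N-x_\star|\Omega|\bigr|=o(x_\star)L^2$. Doublons have density $o(x_\star)$ by Lemma 3.4. The electron density concentrates as $L\to\infty$, because $p$ is differentiable. Therefore
$$
|\Omega|/L^2=x/x_\star+o(1)\quad\text{with probability }1-o(1). \tag{3.25}
$$
We will contradict this. Fix $\varepsilon$ small depending on $\eta$, and then fix $R$ large. Let the number of nodes per side be a large power of two.

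*Revealing contours.* Probes of different cells commute, so the labels form a classical random field that can be revealed adaptively. To *inspect* a node, probe all cells within distance $3R$ that have not yet been probed. Distances between nodes are measured in the sup norm, in units of $R$. A *cluster* is a component of mixed nodes, where nodes at distance at most $3$ are joined.

For dyadic $n\ge4$, take a uniformly shifted square grid of period $n$ and thickness three nodes. Inspect its nodes. Whenever an inspected node is mixed, inspect all nodes within distance $3$. This reveals exactly the clusters that meet the grid.

Let $\varrho_n$ be the expected density of revealed mixed nodes, and put
$$
\mathcal X_n=\mathbb E\bigl[1_{0\text{ mixed}}\min\{n,1+\operatorname{diam}(\text{cluster of }0)\}\bigr].
$$
Then $c\mathcal X_n\le n\varrho_n\le C\mathcal X_n$. The density of inspected nodes is at most $C(\varrho_n+1/n)$. We claim that, uniformly in $n$,
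$$
\mathcal X_n\le\varepsilon\quad\Longrightarrow\quad\mathcal X_n=o(1). \tag{3.26}
$$

Let $\mathsf M$ be the set of nodes within distance $1$ of a revealed mixed node. We color the other nodes AF or FM, using only the revealed information. An inspected node receives its label.

The inspected set is connected. So each component of uninspected nodes has an outer boundary that is connected when diagonal steps are allowed [22]. That boundary has no mixed nodes, and hence has a single label. Give the component this color. Adjacent nodes outside $\mathsf M$ then have the same color.

If the color of a node differs from its true label, the node belongs to, or is surrounded by, an unrevealed cluster. Such a cluster has diameter less than $n$, and its diameter is at most three times its size. Counting bounding boxes shows that this happens with probability at most $C\mathcal X_n$. If $\mathcal X_n\le\varepsilon$, then by (3.25) each color has probability at least $\eta/2$.

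*Reassembly.* Fix one color. Let $\mathsf F$ be its set of nodes, and put $f=\mathbb P(j\in\mathsf F)$. Take independent copies of the Gibbs state, explore each, and call the resulting sets $\mathsf F_1,\mathsf F_2,\dots$ and $\mathsf M_1,\mathsf M_2,\dots$. Assign each node to the first $i$ for which it lies in $\mathsf F_i$. This is the dead-leaves construction [16]. Let $V_i$ be the union of the corresponding squares $S_j+\mathbf v$, with one common independent shift $\mathbf v$. In copy $i$, inspect the nodes along $\partial V_i$. Then join the copies by Proposition 3.9.

Given copy $i$, each node of $\mathsf F_i$ is assigned to it with probability $(1-f)^{i-1}$. So the expected sum of the energies of the pieces, before the additional inspections, is $f^{-1}\mathbb E\sum_{j\in\mathsf F}K_j$.

The expected sum of their entropies is at least $f^{-1}\mathbb E\,\mathsf S(\mathsf F)$, where $\mathsf S(\mathsf F)$ is the entropy of the conditional state on the shifted squares of $\mathsf F$. This is Shearer's argument: order the squares, expand each entropy by the chain rule, and use strong subadditivity [15]. Strong subadditivity holds for even fermion states as well [1].

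Probing or altering $k$ sites lowers the mean entropy of any region by at most $Ck$. Since $\beta^{-1}=o(\kappa^4)$, Lemma 3.4 shows that each additional inspection costs $o(\kappa^2)$ in free energy. The same holds for the entropy lost along each side of a square that is joined.

We now bound the cost of the seams. Suppose adjacent nodes $j,j'$ are assigned to copies $i<i'$. Then $j\in\mathsf F_i$, $j'\in\mathsf M_i$ and $j'\in\mathsf F_{i'}$. The expected number of such pairs is at most $4f^{-1}\mathbb E|\mathsf M|$.

- In copy $i$, the irregular edges on this side cost at most $CI_{j'}$. The quantity $I_{j'}$ is affine in the state, so later probes elsewhere do not change its expectation. The node $j$ and its eight neighbors were inspected and have the chosen label. So the regular edges of the wrong type cost at most $C\varepsilon R\kappa^2$ on average over $\mathbf v$.

- Copy $i'$ is an independent copy conditioned on $j'\in\mathsf F$. Its irregular edges cost at most $Cf^{-1}\mathbb EI_{j'}\le Cf^{-1}\varepsilon R\kappa^2$. Outside an event of conditional probability $Cf^{-1}(\mathcal X_n+o(1))$, the node $j'$ and its neighbors have the chosen label. So its edges of the wrong type also cost at most $Cf^{-1}\varepsilon R\kappa^2$.

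Apply (3.24) to the reassembled state, take expectations, and multiply by $f$. This gives
$$
\mathbb E\Bigl[\sum_{j\in\mathsf F}K_j-\beta^{-1}\mathsf S(\mathsf F)\Bigr]\ge-C\,\mathbb E\sum_{j\in\mathsf M}I_j-C_\eta\,\varepsilon R\kappa^2\,\mathbb E|\mathsf M| . \tag{3.27}
$$

Return to a single copy. Its free energy was zero, and the exploration raises it by $o(\kappa^2)$ per inspected node. Split its energy and entropy among $\mathsf M$ and the two colors, using subadditivity. Apply (3.27) to both colors, and Lemma 3.10 on $\mathsf M$. The terms $\mathcal Z_j$ are controlled by (3.9). Dividing by $\kappa^2$ and by the number of nodes, we obtain
$$
0\ge\bigl(c\sqrt\varepsilon-C_\eta\varepsilon\bigr)R\,\varrho_n-o(1)\bigl(\varrho_n+1/n\bigr).
$$
For small $\varepsilon$ this forces $n\varrho_n=o(1)$, which proves (3.26).

*Conclusion.* We have $\mathcal X_4=o(1)$ and $\mathcal X_{2n}\le2\mathcal X_n$. By induction, (3.26) gives $\mathcal X_n=o(1)$ for every dyadic $n$ up to the number of nodes per side.

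At that last value of $n$, a cluster of diameter at least $n/4$ exists with probability at most $C\mathcal X_n=o(1)$. If there is none, planar duality shows that all nodes outside the bounding boxes of the clusters have the same label. These boxes cover an expected fraction at most $C\mathcal X_n$ of the torus.

Hence, with probability $1-o(1)$, the fraction $|\Omega|/L^2$ is at most $C\varepsilon$ or at least $1-C\varepsilon$. This contradicts (3.25) when $C\varepsilon<\eta/2$, and proves both theorems. ∎
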